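\documentclass{article}

\usepackage{indentfirst}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\theorembodyfont{\upshape}
\newtheorem{rem}[theo]{Remark}

\numberwithin{equation}{section}

\begin{document}
\title{\textsc{Periodic test fields and planar differential constraints of non-constant rank}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{small}
\textbf{Abstract. }The lower semicontinuity theorem of Fonseca and M\"uller \cite{FM} is extended beyond the constant rank condition, with no change in the definition of $\A$-quasiconvexity. For any homogeneous operator in two variables whose rank drops only along rational directions, and any $1<p<\infty$, Jensen's inequality for periodic $\A$-free fields is shown to be necessary and sufficient for weak lower semicontinuity. Rationality cannot be dispensed with: four directions with an irrational cross-ratio can defeat every period lattice. The proof combines the equi-integrability and freezing argument of \cite{BF} with the structure theorem of Host and Kra \cite{HK}.\\

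\end{small}

\section{Introduction}

This article deals with the weak lower semicontinuity of integral functionals along sequences that obey a linear differential constraint whose symbol does not have constant rank. Changes of rank are common: they occur for systems of transport equations with several speeds, and for gradients confined to a subspace of matrices. The question is whether Jensen's inequality for the \emph{periodic} solutions of the constraint is then still sufficient for lower semicontinuity. We show that, in two variables, the answer depends on the arithmetic of the directions along which the rank drops.

For gradients, the sufficiency of quasiconvexity goes back to \cite{Mo} and \cite{AF}. General constraints come from compensated compactness \cite{Mur,Ta1}; see also \cite{Da}. The reference result is that of \cite{FM}: under Murat's constant rank condition, $\A$-quasiconvexity is necessary and sufficient (see \cite{Ra,GR1} for operators of any order). Its proof projects a localized sequence onto the periodic solutions, and the estimate for that projection holds only when the rank is constant \cite{GR2}. What happens otherwise is a long-standing question, discussed in \cite{Ra,GR1} and lately in \cite{CR}. Quadratic integrands are covered by \cite{Ta1}. For general integrands, the closest results concern particular operators. M\"uller \cite{Mu} proved Tartar's conjecture \cite{Ta2} for the system $\partial_2v_1=\partial_1v_2=0$. This was extended to all dimensions and exponents in \cite{LMM}, and to upper triangular $2\times2$ gradients in \cite{HKL}. These proofs rely on the Haar system, and show that convexity along the wave cone is enough. With three directions in the plane, that is false \cite{Ta1,Sv}, and no characterization seems to have been published even for Tartar's operator $(\partial_1v_1,\partial_2v_2,(\partial_1+\partial_2)v_3)$.

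We prove that the theorem of \cite{FM} holds, for every $1<p<\infty$, for \emph{every} homogeneous operator in two variables whose exceptional directions are rational, whatever their number. Conversely, for any finite set of directions which is not rational, it fails for some operator with exceptional directions in that set. If the period lattice may be chosen freely, the dividing line is the rationality of the cross-ratios. The positive result extends to a class of operators in higher dimension which contains those of constant rank and that of \cite{LMM}.

The scheme of the proof is borrowed from Babadjian and Francfort \cite{BF}, who study thin films with a merely measurable heterogeneity. They first make their sequence equi-integrable by means of \cite{BoFo}. They then double the space variable, freeze the heterogeneity at the second point, apply the result known for the frozen density, and average over the frozen point. Equi-integrability makes the cost of freezing vanish. In our problem the heterogeneity is created by the sequence itself: the oscillations in a given range of scales see the coarser part of the field as a slowly varying coefficient.

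Freezing leaves us with exact solutions on the whole space, and these need not be periodic. They cannot be cut off, and a sum of plane waves in three or more directions cannot be made periodic by repeating its restriction to a square. We overcome this with the structure theorem of \cite{HK}, which locates all correlations between such waves on a nilmanifold, where the orbits can be closed up. The closest precedent for that step is \cite{CS}, where periodic nilsequences are used to transfer averages over linear forms between cyclic groups.

Let $N\geq2$, and let $\A=\sum_{|\alpha|=k}A_\alpha\partial^\alpha$ be an operator of order $k\geq1$ with constant real coefficients, acting on maps from $\R^N$ into $\R^d$. Its symbol is $A(\xi):=\sum A_\alpha\xi^\alpha$. As in \cite{FM}, a continuous function $f:\R^d\to\R$ is \emph{$\A$-quasiconvex} if
\begin{equation}\label{qc}
f(z)\leq\int_{Q}f(z+\varphi(x))\,dx,\qquad Q:=(0,1)^N,
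\end{equation}
for all $z\in\R^d$ and all smooth $\Z^N$-periodic $\varphi$ with zero mean and $\A\varphi=0$. By scaling, the period may be any cube. We will assume that
\begin{itemize}
\item[(H)] there exist pairwise non-parallel vectors $\xi_1,\dots,\xi_m\in\Z^N\setminus\{0\}$ and a smooth $0$-homogeneous map $\Pi$ on $\R^N\setminus\{0\}$ such that $\Pi(\xi)$ is the orthogonal projection onto $\ker A(\xi)$ whenever $\xi$ lies on none of the lines $\R\xi_j$.
\end{itemize}
We take the entries of each $\xi_j$ to be coprime, so that $h\mapsto\xi_j\cdot h$ maps $\Z^N$ onto $\Z$. The case $m=0$ is that of constant rank.

The second section shows that (\ref{qc}) passes from periodic fields to stationary ones. The third section contains the lower semicontinuity theorem under (H). In the fourth section we specialize to $N=2$, where (H) reduces to the rationality of the exceptional directions, and we give the counterexamples.

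Regarding notation, $\T^N:=\R^N/\Z^N$, $\langle\varphi\rangle$ is the mean of a periodic function, and $B_R$ is the ball of center $0$ and radius $R$. We write $P_j$ for the orthogonal projection onto $\ker A(\xi_j)$, $\mathrm{pr}_j$ for that onto $\xi_j^\perp\subset\R^N$, and $A^\dagger$ for the Moore--Penrose inverse. The operator $b(D)$ multiplies $e^{2\pi i\xi\cdot x}$ by $b(\xi)$; homogeneous symbols are set to $0$ at $\xi=0$. The $p$-Wasserstein distance is $d_p$. Recall that $\nu\mapsto\int f\,d\nu$ is $d_p$-continuous if $f$ is continuous and has $p$-growth, that is, $|f|\leq C(1+|\cdot|^p)$.

\section{Periodic approximation of stationary fields}

In this section we assume (H). A random field is called stationary if its law is invariant under translations.

\begin{theo}\label{t2}
Let $1<p<\infty$, and let $\Xi$ be a stationary random element of $C^1(\R^N;\R^{d\times N})$ with $\E|\Xi(0)|^p+\E|D\Xi(0)|^p<\infty$. Assume that $w:=\dv\Xi$ almost surely satisfies $\A w=0$ in the sense of distributions. Then, for any $\A$-quasiconvex $f$ with $p$-growth and any $z\in\R^d$,
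$$\E f(z+w(0))\geq f(z).$$
\end{theo}

The heart of the matter is a discrete statement. Let $\Sigma$ be a finite set and $S$ the shift on $\Sigma^\Z$. The group $\Z^N$ acts on $\mathcal X':=(\Sigma^\Z)^m$ and on $\mathcal X:=\Sigma^{\Z^N}\times\mathcal X'$ by
$$T^h(\sigma_0,\sigma_1,\dots,\sigma_m):=\big(\sigma_0(\cdot+h),S^{\xi_1\cdot h}\sigma_1,\dots,S^{\xi_m\cdot h}\sigma_m\big).$$
An invariant probability measure with finite support will be called \emph{periodic}.

\begin{prop}\label{dense}
Every invariant probability measure on $\mathcal X$ is a weak-* limit of periodic measures.
\end{prop}

We recall the published results that enter the proof. For an ergodic system $(Y,\mu,S)$ and a bounded real function $F$, set
$$\nn{F}_1:=\Big|\int F\,d\mu\Big|,\qquad \nn{F}_{i+1}^{2^{i+1}}:=\lim_{n\to\infty}\frac1n\sum_{t=0}^{n-1}\nn{F\cdot F\circ S^t}_i^{2^i}.$$
By \cite{HK} (see Lemma 4.3 and Theorem 10.1 there), these limits exist, and there is a factor $\mathcal Z_{i-1}$ such that $\nn{F}_i=0$ if and only if $\E(F|\mathcal Z_{i-1})=0$. This factor is an inverse limit of nilsystems, that is, of translations $y\mapsto ay$ on compact quotients $G/\Gamma$ of nilpotent Lie groups by discrete subgroups. At the price of enlarging $G/\Gamma$, so that the measure lives on a submanifold, we may and will take $G$ connected and simply connected (\cite{Le}, Section 1.11).

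For such a $G$, the rational span of $\log\Gamma$ is a $\Q$-form of the Lie algebra of $G$. Let $\mathfrak h$ be a rational subalgebra and $H:=\exp\mathfrak h$. Then $H\cap\Gamma$ is a lattice in $H$, the set $H_\Q:=\exp\mathfrak h_\Q$ is a dense subgroup of $H$, and $H\cap\Gamma$ has finite index in any finitely generated subgroup of $H_\Q$ that contains it (\cite{CG}, Chapter 5). Finally, the flow generated by $U\in\mathfrak h$ on $H/(H\cap\Gamma)$ is uniquely ergodic if $U$ lies in no proper rational subspace of $\mathfrak h$ containing $[\mathfrak h,\mathfrak h]$ (see \cite{AGH}).

Proposition \ref{dense} will follow from Lemmata \ref{vN} and \ref{nil}. The first is a version of the usual generalized von Neumann inequality.

\begin{lem}\label{vN}
Let $\mu$ be an ergodic measure on $\mathcal X'$, and let $\mathcal Z^j$ be the factor $\mathcal Z_{m-1}$ of its $j$-th marginal. For all bounded measurable $F_1,\dots,F_m$,
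$$\int\prod_{j=1}^mF_j(\sigma_j)\,d\mu=\int\prod_{j=1}^m\E(F_j|\mathcal Z^j)(\sigma_j)\,d\mu.$$
\end{lem}
\textit{Proof. }Each marginal is ergodic for $S$. By symmetry and multilinearity, it suffices to show that the left-hand side vanishes if $\nn{F_1}_m=0$. For $j\geq2$, choose $h_j\in\Z^N$ with $\xi_j\cdot h_j=0$ and $c_j:=\xi_1\cdot h_j>0$. Given a bounded function $F$ of $\sigma_1$, let $I_i(F)$ be the supremum of $|\int F\,\Phi_2\cdots\Phi_i\,d\mu|$ over all real functions $\Phi_j$ on $\mathcal X'$ with $|\Phi_j|\leq1$ and $\Phi_j\circ T^{h_j}=\Phi_j$. Thus $I_1(F)=\nn{F}_1$.

Condition on the $T^{h_i}$-invariant sets. The Cauchy--Schwarz inequality and the mean ergodic theorem give
$$I_i(F)^2\leq\limsup_{n\to\infty}\frac1n\sum_{t=0}^{n-1}I_{i-1}(F\cdot F\circ S^{c_it}).$$
If $I_{i-1}\leq C\nn{\cdot}_{i-1}$, then by H\"older's inequality the right-hand side is at most $C\big(c_i\nn{F}_i^{2^i}\big)^{2^{1-i}}$. Hence $I_m(F)\leq C\nn{F}_m$ by induction. Since $F_j(\sigma_j)$ is $T^{h_j}$-invariant, the result follows.\hfill$\Box$

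\begin{lem}\label{nil}
Let $G_j/\Gamma_j$, $1\leq j\leq m$, be as above. Each $a=(a_j)\in\prod G_j$ defines an action $(h,y)\mapsto(a_j^{\xi_j\cdot h}y_j)_j$ of $\Z^N$ on $\prod G_j/\Gamma_j$. Let $\lambda$ be an ergodic probability measure for this action. Then there exist points $b$, arbitrarily close to $a$, such that $\lambda$ is a weak-* limit of finitely supported probability measures invariant under the action defined by $b$.
\end{lem}
\textit{Proof. }Pick a point whose orbit is equidistributed with respect to $\lambda$. After conjugating each $\Gamma_j$, we may assume that it is the identity coset. Set $G:=\prod G_j\times\R^N$ and $\Gamma:=\prod\Gamma_j\times\Z^N$. For $U=(U_j)$ in the Lie algebra of $\prod G_j$ and $x\in\R^N$, define
$$\mathfrak u_U(x):=\big((\xi_1\cdot x)U_1,\dots,(\xi_m\cdot x)U_m,x\big).$$
For \emph{every} $U$ these vectors commute, so $x\mapsto\exp\mathfrak u_U(x)$ is a homomorphism from $\R^N$ into $G$.

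Take $U:=\log a$. Let $\mathfrak h$ be the smallest rational subalgebra that contains $\mathfrak u_U(\R^N)$, and set $H:=\exp\mathfrak h$, $\Lambda:=H\cap\Gamma$. The proper rational subspaces of $\mathfrak h$ containing $[\mathfrak h,\mathfrak h]$ are subalgebras, and there are countably many of them. Some $\mathfrak u_U(x)$ therefore avoids them all, and the action of $\R^N$ on $H/\Lambda$ is uniquely ergodic.

Let $H_0$ be the preimage of $\Z^N$ under the projection $H\to\R^N$. The action on $H/\Lambda$ is the suspension of the action of $\Z^N$ on the compact space $H_0/\Lambda$. The latter is thus uniquely ergodic too, and its invariant measure is the $H_0$-invariant probability measure $\lambda_0$. Considering the orbit of the identity coset, we see that $\lambda_0$ projects onto $\lambda$.

Since the $\xi_j$ are integer vectors, the conditions $\mathfrak u_{U'}(e_i)\in\mathfrak h$, $1\leq i\leq N$, define a rational affine subspace. It contains $U$, so it contains rational points $U'$ arbitrarily close to $U$. Fix one, and set $b:=\exp U'$ and $g_i:=\exp\mathfrak u_{U'}(e_i)\in H_0\cap H_\Q$. The group $H_0$ is generated by the $g_i$ and by the kernel of $H\to\R^N$, which is connected and rational. Hence $H_0\cap H_\Q$ is dense in $H_0$.

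Exhaust $H_0\cap H_\Q$ by an increasing sequence of finitely generated subgroups $\Lambda_n$ that contain $\Lambda$ and the $g_i$. The uniform measure on the finite set $\Lambda_n/\Lambda$ is $\Lambda_n$-invariant. Any limit point of these measures is $H_0$-invariant, so they converge to $\lambda_0$. Their projections onto $\prod G_j/\Gamma_j$ have the required properties.\hfill$\Box$
\\
\\
\textit{Proof of Proposition \ref{dense}. }We treat $\mathcal X'$ first, and then add the unconstrained component.\\
\textit{Step 1. }Let $\mu$ be invariant on $\mathcal X'$. The closure of the set of periodic measures is convex, so we may assume that $\mu$ is ergodic. Fix $K\geq1$ and $\e>0$. It is enough to find a periodic measure that reproduces, up to $C\e$, all integrals $\int\prod F_j(\sigma_j)\,d\mu$ in which $F_j$ is the indicator of a set depending only on $\sigma_j(-K),\dots,\sigma_j(K)$.

There are finitely many such $F_j$. By Lemma \ref{vN} and the structure theorem, there exist measurable maps $\pi_j:\Sigma^\Z\to G_j/\Gamma_j$ and $a_j\in G_j$, with $\pi_j\circ S=a_j\pi_j$, such that
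\begin{equation}\label{p1}
\Big|\int\prod F_j(\sigma_j)\,d\mu-\int\prod\overline F_j(y_j)\,d\lambda\Big|\leq\e.
\end{equation}
Here $\overline F_j(y):=\E(F_j|\pi_j=y)$, and $\lambda$ is the image of $\mu$ under $(\pi_1,\dots,\pi_m)$, which is ergodic.

Take an integer $L\geq K/\e$. Let $\rho_j(y)$ be the conditional law of the word $\sigma_j(0),\dots,\sigma_j(L-1)$ given $\pi_j=y$. Choose a continuous map $\rho_j'$, from $G_j/\Gamma_j$ into the probability measures on $\Sigma^L$, with $\int\|\rho_j(y_j)-\rho'_j(y_j)\|_{\ell^1}\,d\lambda\leq\e$. Define the continuous function
$$\Phi_j(b_j,y):=\frac1L\sum_{K\leq s<L-K}\int F_j\circ S^s\;d\rho_j'(b_j^{-s}y).$$
If $b_j=a_j$ and $\rho'_j$ is replaced by $\rho_j$, each term of the sum equals $\overline F_j(y)$. Therefore
\begin{equation}\label{p2}
\int|\Phi_j(a_j,y_j)-\overline F_j(y_j)|\,d\lambda\leq3\e.
\end{equation}
By continuity and Lemma \ref{nil}, we can choose $b$, and then a finitely supported $\lambda'$ invariant under the action defined by $b$, such that
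\begin{equation}\label{p3}
\Big|\int\prod\Phi_j(b_j,y_j)\,d\lambda'-\int\prod\Phi_j(a_j,y_j)\,d\lambda\Big|\leq\e.
\end{equation}

Let $L'$ be a multiple of $L$ such that $b_j^{L'}y_j=y_j$ for all $j$ and all $y$ in the support of $\lambda'$. Draw $y$ with law $\lambda'$, and independent uniform offsets $o_j\in\Z/L\Z$. For each $j$, and each $t\in\Z/L'\Z$ congruent to $o_j$ modulo $L$, draw independently the word $\sigma_j(t),\dots,\sigma_j(t+L-1)$ with law $\rho_j'(b_j^ty_j)$. This produces $L'$-periodic sequences whose joint law is invariant, hence periodic. Given $y$, the $\sigma_j$ are independent, and the conditional expectation of $F_j(\sigma_j)$ differs from $\Phi_j(b_j,y_j)$ by at most $2K/L$. In view of (\ref{p1})--(\ref{p3}), this law is the measure we seek.
\\
\textit{Step 2. }Let $\mu$ be invariant on $\mathcal X$, and let $\mu'_n$ be periodic measures that converge to its marginal on $\mathcal X'$. Call the \emph{pattern} on a cube of $\Z^N$ the family of symbols $\sigma_j(\xi_j\cdot h)$, for $1\leq j\leq m$ and $h$ in the cube. Fix $L$. Draw $(\sigma_1,\dots,\sigma_m)$ with law $\mu_n'$, and let $L'$ be a multiple of $L$ and of all the periods. Tile $(\Z/L'\Z)^N$ by cubes of side $L$, with a uniform offset. On each cube, draw $\sigma_0$ independently from its conditional law under $\mu$ given the pattern, arbitrarily if the pattern has $\mu$-measure zero.

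The resulting measure is periodic. As $n\to\infty$, the joint law of $\sigma_0$ and the pattern on a tile converges to that given by $\mu$. A fixed finite window lies within one tile with probability $1-O(1/L)$, and every cylinder function depends only on $\sigma_0$ and the pattern in some finite window. We conclude by letting $n\to\infty$ and then $L\to\infty$.\hfill$\Box$
\\
\\
\textit{Proof of Theorem \ref{t2}.}\\
\textit{Step 1. }We take $C^1(\R^N;\R^{d\times N})$, with the law of $\Xi$, as probability space, and identify a stationary field with its value at $0$. Translations act on $L^p$ of this space as a strongly continuous group of isometries. Let $E_j$ be the conditional expectation with respect to the sets invariant under translations in $\xi_j^\perp$, and $E_*$ that for all translations. These operators commute, and $E_iE_j=E_*$ if $i\neq j$.

Fix an even $\beta\in C_c^\infty(\R^N)$ equal to $1$ near $0$. As $r\to\infty$, we have $\beta(D/r)\to I$ and, by the mean ergodic theorem, $\beta(r\,\mathrm{pr}_jD)\to E_j$ and $\beta(rD)\to E_*$, strongly in $L^p$. Since $\beta(rD)\,\dv\Xi=O(1/r)$, we get $E_*w=0$, and thus
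$$w=\prod_{j=1}^m(I-E_j)w+\sum_{j=1}^mE_jw.$$
Set
$$b(\xi):=\beta(\xi/r)-\beta(r\xi),\qquad b_0(\xi):=b(\xi)\prod_{j=1}^m\big(1-\beta(r\,\mathrm{pr}_j\xi)\big),$$
and $w_0:=w$, $w_j:=E_jw$. Then $w^r:=b_0(D)w_0+\sum_{j\geq1}b(D)w_j$ converges to $w$ in $L^p$.

The symbol $b_0$ has compact support away from the origin and from the lines $\R\xi_j$, where the rank is locally constant. So $b_0(I-\Pi)=(b_0A^\dagger)A$ with $b_0A^\dagger$ smooth, and $\A w=0$ gives $b_0(D)w=(b_0\Pi)(D)w$. For $j\geq1$, $w_j$ is $\A$-free and of the form $u_j(\xi_j\cdot x)$, so that $A(\xi_j)u_j^{(k)}=0$. Because $b$ vanishes near $0$, it follows that $b(D)w_j=P_jb(D)w_j$. In conclusion,
$$w^r=\sum_{j=0}^m\kappa_j*w_j,$$
where the Schwartz kernels $\kappa_j$ have symbols $b_0\Pi$ for $j=0$ and $bP_j$ for $j\geq1$.

The gain is the following. If $\tilde w_0$ is \emph{any} periodic field, and $\tilde w_j$ is \emph{any} periodic function of $\xi_j\cdot x$, with a common period cube, then $\sum\kappa_j*\tilde w_j$ is smooth, periodic, $\A$-free and has zero mean.
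\\
\textit{Step 2. }Fix $r$. Cut $w_0$ into the pieces $w_0(h+\cdot)\in L^p(Q;\R^d)$, $h\in\Z^N$, and $u_j$ into the pieces $u_j(t+\cdot)\in L^p((0,1);\R^d)$, $t\in\Z$. For each $j$, replace every piece by its image under one Borel map with finite range. The new fields $\tilde w_j$ are jointly stationary under $\Z^N$, and $\tilde w_j$ is still a function of $\xi_j\cdot x$ for $j\geq1$. By separability, we can make $\E\int_Q|\tilde w_j-w_j|^p\,dx$ as small as we wish. The same is then true of $\E\int_Q|\sum\kappa_j*\tilde w_j-w^r|^p\,dx$.

The fields $\tilde w_j$ are coded by a random element $\sigma$ of $\mathcal X$ with an invariant law, for a suitable finite $\Sigma$. The function
$$\Phi(\sigma):=\int_Qf\Big(z+\sum_{j=0}^m\kappa_j*\tilde w_j\Big)dx$$
is continuous on $\mathcal X$, since the kernels decay rapidly. By (\ref{qc}) and Step 1, its average over any finite orbit is at least $f(z)$. Proposition \ref{dense} yields $\E\Phi(\sigma)\geq f(z)$. Removing the two approximations, thanks to the $p$-growth of $f$, we obtain $\E f(z+w(0))\geq f(z)$.\hfill$\Box$

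\section{Lower semicontinuity without constant rank}

Let $\Omega$ be a bounded open subset of $\R^N$ and $1<p<\infty$. We consider a Carath\'eodory function $f:\Omega\times\R^d\to\R$ with $0\leq f(x;z)\leq C(1+|z|^p)$. Our main result is the following.

\begin{theo}\label{main}
Assume (H). The inequality
\begin{equation}\label{lsc}
\int_\Omega f(x;v)\,dx\leq\liminf_{n\to\infty}\int_\Omega f(x;v_n)\,dx
\end{equation}
holds whenever $v_n\rightharpoonup v$ in $L^p(\Omega;\R^d)$ and $\A v_n\to\A v$ in $W^{-k,p}(\Omega)$ if and only if $f(x;\cdot)$ is $\A$-quasiconvex for a.e. $x\in\Omega$.
\end{theo}

Sufficiency will be deduced from Lemmata \ref{equi} and \ref{core}. Both involve sequences of maps from $\T^N$ into $\R^d$ such that
\begin{equation}\label{good}
\langle v_n\rangle=0,\qquad\sup_n\|v_n\|_{L^r}<\infty\ \text{ for all }r<\infty,\qquad\mathfrak a(D)v_n\to0\ \text{ in }L^2,
\end{equation}
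where $\mathfrak a(\xi):=A(\xi/|\xi|)$.

\begin{lem}\label{equi}
Let $\{y_n\}$ be bounded in $L^p(\T^N;\R^d)$, with $\langle y_n\rangle\to0$ and $\A y_n\to0$ in $W^{-k,p}(\T^N)$. Assume that the distribution of $y_n$ converges weakly to a probability measure $\nu$. For any $\delta>0$, there exists a sequence $\{v_n\}$ satisfying (\ref{good}) whose distributions $\nu_n$ satisfy $\limsup_nd_p(\nu_n,\nu)\leq\delta$.
\end{lem}

\begin{lem}\label{core}
If $\{v_n\}$ satisfies (\ref{good}), and $g:\R^d\to\R$ is $\A$-quasiconvex with polynomial growth, then $\liminf_n\langle g(z+v_n)\rangle\geq g(z)$ for all $z\in\R^d$.
\end{lem}

\noindent\textit{Proof of Lemma \ref{equi}. }As in \cite{FM}, we truncate and then project, but the projection is only approximate. Let $y^{[M]}$ be the radial truncation of $y$ at height $M$, and fix $p_0\in(1,p)$. If $M_n\to\infty$ slowly enough, the distribution of $y_n':=y_n^{[M_n]}$ converges to $\nu$ for $d_p$. In particular $\{|y'_n|^p\}$ is equi-integrable. Moreover $y_n'-y_n\to0$ in $L^{p_0}$, so $\langle y_n'\rangle\to0$ and $\mathfrak a(D)y'_n\to0$ in $L^{p_0}$.

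Let $\theta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For small $\eta>0$, set
$$\theta_{j,\eta}(\xi):=\theta\Big(\frac{|\mathrm{pr}_j\xi|}{\eta|\xi_j\cdot\xi|}\Big),\qquad\theta_{0,\eta}:=1-\sum_{j=1}^m\theta_{j,\eta},\qquad\Pi_\eta:=\theta_{0,\eta}\Pi+\sum_{j=1}^m\theta_{j,\eta}P_j.$$
The symbol $\theta_{j,\eta}$ is the composition of the Mikhlin multiplier $\theta_{j,1}$ with an invertible linear map. Its norm as a multiplier on $L^r(\R^N)$, $1<r<\infty$, is thus independent of $\eta$. By transference \cite{dL}, the operators $\theta_{j,\eta}(D)$ and $\Pi_\eta(D)$ are bounded on $L^r(\T^N)$, uniformly in $\eta$. Since $A\Pi=0$ and $A(\xi_j)P_j=0$, we also have
\begin{equation}\label{e1}
|\mathfrak a(\xi)\Pi_\eta(\xi)|\leq C\eta.
\end{equation}

The symbol $\theta_{0,\eta}$ vanishes near the lines $\R\xi_j$, so $\theta_{0,\eta}(I-\Pi)=(\theta_{0,\eta}\mathfrak a^\dagger)\mathfrak a$ with a smooth first factor. Further,
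$$I-P_j=\Big(\frac{\xi_j\cdot\xi}{|\xi_j||\xi|}\Big)^k\mathfrak a(\xi_j)^\dagger\mathfrak a(\xi)+R_j(\xi),$$
where $R_j$ is smooth, $0$-homogeneous and vanishes on $\R\xi_j$. The operator $(\theta_{j,\eta}R_j)(D)$ has norm $O(\eta)$ on $L^2$ and is uniformly bounded on each $L^r$. By interpolation, its norm on $L^{p_0}$ tends to $0$ with $\eta$. Consequently
$$\lim_{\eta\to0}\limsup_{n\to\infty}\|y_n'-\Pi_\eta(D)y_n'\|_{L^{p_0}}=0,$$
and we can choose $\eta_n\to0$ so that $y_n'-\Pi_{\eta_n}(D)y_n'\to0$ in measure.

Define $v_n:=\Pi_{\eta_n}(D)\big((y_n')^{[M]}\big)$. By (\ref{e1}), this sequence satisfies (\ref{good}). Up to a term that tends to $0$ in measure, $v_n-y'_n$ equals $\Pi_{\eta_n}(D)\big((y_n')^{[M]}-y_n'\big)$. By equi-integrability, the latter has $L^p$ norm at most $\delta$ for all $n$ if $M$ is large. Since $\{|v_n-y_n'|^p\}$ is equi-integrable, $\limsup_n\|v_n-y_n'\|_{L^p}\leq\delta$.\hfill$\Box$\\

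We now prepare the proof of Lemma \ref{core}, in which we may take $z=0$. Choose an even integer $q$ larger than $N$, than $3$, and than the growth exponent of $g$. Set
$$\Psi(y):=|y|^2+|y|^q.$$
Following a familiar device (see e.g. \cite{Kr}), we replace $g$ by the mollification at scale $\e$ of $\max\{g,\e\Psi-1/\e\}$. These functions are $\A$-quasiconvex, are bounded in modulus by $C(1+\Psi)$, and converge locally uniformly to $g$ as $\e\to0$. In view of (\ref{good}), it is enough to prove the lemma for them. We thus assume that $g$ is smooth, and that it lies above a convex polynomial of degree $q$ which is bounded from below, with equality on a neighborhood of $\{|z|\geq M\}$ for some $M$.

Let $\vartheta:\R^d\to[0,1]$ be Lipschitz, equal to $1$ on $B_M$ and to $0$ outside $B_{M+1}$. Define
$$\mathcal G(z;y):=g(z+y)-g(z)-Dg(z)y,\qquad W(z;y):=\vartheta(z)\mathcal G(z;y).$$
Since $\mathcal G(z;y)\geq0$ for $|z|\geq M$, we have $W\leq\mathcal G$. From $|D^ig(z)|\leq C(1+|z|)^{q-i}$, $i\leq3$, and the inequalities of Taylor and Young, we get
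\begin{eqnarray}
&&|D_z\mathcal G(z;y)|\leq C(1+|z|)^{q-3}\Psi(y),\label{g0}\\
&&|W(z;y)|\leq C\Psi(y),\qquad|W(z;y)-W(z';y)|\leq C\min\{1,|z-z'|\}\Psi(y),\label{g1}\\
&&|W(z;y-e)-W(z;y)|\leq\e\Psi(y)+C_\e\Psi(e)\quad\text{for all }\e>0.\label{g2}
\end{eqnarray}
We view $W$ as a heterogeneous density, with $z$ as the heterogeneity. The next lemma is the result for the frozen density. For a smooth field $\psi$, we write $[\psi](x):=\big(\sum_{i=0}^{k+1}|D^i\psi(x)|^2\big)^{1/2}$.

\begin{lem}\label{frozen}
For any $\delta>0$ there exists $C_\delta$ such that, for all $z\in\R^d$ and $\psi\in C_c^\infty(\R^N;\R^{d\times N})$,
$$\int_{\R^N}W(z;\dv\psi)\,dx\geq-\delta\int_{\R^N}\Psi([\psi])\,dx-C_\delta\int_{\R^N}|\A\,\dv\psi|^2\,dx.$$
\end{lem}
\textit{Proof. }Otherwise, there exist $z_n$ and $\psi_n$ that violate the inequality with $C_\delta=n$. Set $\varphi_n:=\dv\psi_n$ and $m_n:=\int\Psi([\psi_n])\,dx$. Then $m_n>0$, $|z_n|\leq M+1$ and, by (\ref{g1}),
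\begin{equation}\label{f1}
\int\mathcal G(z_n;\varphi_n)\,dx\leq-\delta m_n,\qquad\int|\A\varphi_n|^2\,dx\leq\frac{Cm_n}n.
\end{equation}
We normalize these fields by adding up random translates. Fix $\tau\in(0,1)$. Choose an integer $I$ and $L>0$, depending on $n$, such that $IL^{-N}m_n=\tau$ and the support of $\psi_n$ lies inside a cube of side $L$. Extend $\psi_n$ and $\varphi_n$ periodically from that cube, let $Y_1,\dots,Y_I$ be independent and uniformly distributed on it, and set
$$\Xi_n(x):=\sum_{i=1}^I\big(\psi_n(x+Y_i)-\langle\psi_n\rangle\big),\qquad S_j:=\sum_{i=1}^j\varphi_n(Y_i).$$
The field $\Xi_n$ is stationary and $\dv\Xi_n(0)=S_I$. The summands and their derivatives are independent and centered. Rosenthal's inequality \cite{Ro} and (\ref{f1}) give
\begin{equation}\label{f2}
\E\Psi([\Xi_n](0))+\max_j\E\Psi(S_j)\leq C\tau,\qquad\E|\A\,\dv\Xi_n(0)|^2\leq\frac Cn.
\end{equation}
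We add the summands one at a time, as in Lindeberg's method. By (\ref{g0}), (\ref{f1}) and (\ref{f2}),
\begin{eqnarray*}
\E g(z_n+S_I)-g(z_n)&=&\sum_{j=1}^I\E\,\mathcal G(z_n+S_{j-1};\varphi_n(Y_j))\\
&\leq&-\delta\tau+C\tau\max_j\E\big(|S_j|+|S_j|^{q-2}\big)\;\leq\;-\delta\tau+C\tau^{3/2}.
\end{eqnarray*}
We fix $\tau$, independently of $n$, so that the last expression is at most $-\delta\tau/2$.

Since $q>N$, (\ref{f2}) and the compact embedding of $W^{2,q}$ into $C^1$ on balls show that the laws of the $\Xi_n$ are tight on $C^1(\R^N;\R^{d\times N})$. Along a subsequence, $z_n\to z$ and $\Xi_n\to\Xi$ in law. The limit is stationary, $\Xi(0)$ and $D\Xi(0)$ have finite moments of order $q$, and $\A\,\dv\Xi=0$ almost surely by (\ref{f2}). As $g$ is bounded from below, Fatou's lemma yields $\E g(z+\dv\Xi(0))\leq g(z)-\delta\tau/2$. This contradicts Theorem \ref{t2}.\hfill$\Box$\\

We next double the variable and average over the frozen point, as in \cite{BF}. Let $\gamma_t$ be the centered Gaussian density on $\R^N$ with covariance $tI$.

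\begin{lem}\label{double}
For any $\delta>0$ there exist $C_\delta$ and $t_\delta$ with the following property. If $t\geq t_\delta$, $\psi$ is smooth, $\zeta:\R^N\to\R^d$ is measurable, and both are periodic with the same period cube, then
$$\Big\langle\int_{\R^N}W\big(\zeta(\cdot);\dv\psi(\cdot+y)\big)\gamma_t(y)\,dy\Big\rangle\geq-\delta\langle\Psi([\psi])\rangle-C_\delta\langle|\A\,\dv\psi|^2\rangle.$$
\end{lem}
\textit{Proof. }For $R\geq4$, let $\chi$ be a cut-off function equal to $1$ on $B_{R-\sqrt R}$ and to $0$ outside $B_R$, whose derivatives of order $1$ to $k+1$ are $O(R^{-1/2})$. For any smooth $\phi$,
$$[\chi\phi]\leq C[\phi],\qquad|\A\,\dv(\chi\phi)|\leq|\A\,\dv\phi|+CR^{-1/2}[\phi].$$
Apply Lemma \ref{frozen}, with a parameter $\delta'$, to $z=\zeta(x)$ and to $y\mapsto\chi(y)\psi(x+y)$. On the layer $B_R\setminus B_{R-\sqrt R}$, whose relative volume is $O(R^{-1/2})$, use (\ref{g1}). After averaging in $x$, we obtain
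\begin{eqnarray*}
&&\Big\langle\frac1{|B_R|}\int_{B_R}W\big(\zeta(\cdot);\dv\psi(\cdot+y)\big)dy\Big\rangle\\
&&\qquad\geq-C\Big(\delta'+\frac1{\sqrt R}+\frac{C_{\delta'}}R\Big)\langle\Psi([\psi])\rangle-2C_{\delta'}\langle|\A\,\dv\psi|^2\rangle.
\end{eqnarray*}
Choose $\delta'$, and then $R_0$, so that the first coefficient is at most $\delta/2$ in modulus for $R\geq R_0$. The density $\gamma_t$ is a mixture of uniform densities on balls $B_R$, and the weight of the radii $R<R_0$ tends to $0$ as $t\to\infty$. For these radii we use (\ref{g1}).\hfill$\Box$
\\
\\
\textit{Proof of Lemma \ref{core}. }We split the scales into blocks, estimate the cost of freezing the coarser part of the field, and apply Lemma \ref{double} to each block. We omit the index $n$ when there is no ambiguity; constants do not depend on it.\\
\textit{Step 1. }Let $u(t,\cdot):=\gamma_t*v$ and $t_i:=4^{-i}$, $i\in\Z$. Let $X$ be uniform on $\T^N$, and let $\mathcal B$ be an independent Brownian motion in $\R^N$. Set
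$$X_i:=X-\mathcal B(t_i)\in\T^N,\qquad M_i:=u(t_i,X_i),$$
and let $\mathcal F_i$ be generated by the $X_j$, $j\leq i$. Each $X_i$ is uniform and independent of $\mathcal B$, so $\mathcal B(t_i)$ is independent of $\mathcal F_i$ and $M_i=\E(v(X)|\mathcal F_i)$. This martingale tends to $0$ uniformly as $i\to-\infty$, and to $v(X)$ in $L^q$ as $i\to+\infty$.

Define $\alpha_i:=\E(\Psi(M_{i+1})|\mathcal F_i)-\Psi(M_i)\geq0$ and $V:=\sum_i\alpha_i$. Then $\E V=\langle\Psi(v)\rangle$, and $\E(\sum_{i\geq j}\alpha_i|\mathcal F_j)\leq\E(\Psi(v(X))|\mathcal F_j)$. Expanding the square, first for partial sums, we get $\E V^2\leq2\E\big(V\Psi(v(X))\big)$. By (\ref{good}),
\begin{equation}\label{c1}
\E V^2\leq4\langle\Psi(v)^2\rangle\leq C.
\end{equation}
Fix a block length $\ell\geq1$ and set $\Delta_a:=M_{a+\ell}-M_a$. Since $\Psi(z+y)-\Psi(z)-D\Psi(z)y\geq c\Psi(y)$ for some $c>0$,
\begin{equation}\label{c2}
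\E(\Psi(\Delta_a)|\mathcal F_a)\leq C\sum_{s=0}^{\ell-1}\E(\alpha_{a+s}|\mathcal F_a),\qquad\text{hence}\qquad\frac1\ell\sum_{a\in\Z}\E\Psi(\Delta_a)\leq C.
\end{equation}
We have $\E g(M_{a+\ell})-\E g(M_a)=\E\,\mathcal G(M_a;\Delta_a)$. Sum this over $a$ in a residue class modulo $\ell$, and average over the classes. As $W\leq\mathcal G$,
\begin{equation}\label{c3}
\langle g(v)\rangle-g(0)\geq\frac1\ell\sum_{a\in\Z}\E\,W(M_a;\Delta_a).
\end{equation}
\textit{Step 2. }For integers $0\leq s\leq s'$, set
$$\omega_n(s,s'):=\sum_{i\in\Z}\E\big(\alpha_i\min\{1,|M_{i-s}-M_{i-s'}|\}\big)\leq C.$$
We pass to a subsequence that realizes the lower limit in the lemma, and along which $\omega_n(s,s')\to\omega(s,s')$ for all $s,s'$. We claim that
\begin{equation}\label{c4}
\omega^*(s):=\sup_{s'\geq s}\omega(s,s')\to0\quad\text{as }s\to\infty.
\end{equation}

Let $J_\e$ be the largest number of disjoint intervals $(i,i']$ with $|M_{i'}-M_i|>\e$. Consider the successive stopping times at which the martingale has moved by more than $\e/2$ since the previous one, starting from the value $0$ at $-\infty$. Each of the above intervals contains one of these times. By orthogonality of martingale increments, $\E J_\e\leq4\langle|v|^2\rangle/\e^2$.

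If (\ref{c4}) fails, there exist $c>0$ and $s_1<s_1'\leq s_2<s_2'\leq\cdots$ with $\omega(s_r,s_r')\geq c$ for all $r$. For each $i$ the intervals $(i-s_r',i-s_r]$ are disjoint. Therefore, by (\ref{c1}) and the Cauchy--Schwarz inequality,
$$\sum_{r=1}^I\omega_n(s_r,s'_r)\leq\E\big(V(\e I+\min\{I,J_\e\})\big)\leq C\Big(\e I+\frac{\sqrt I}\e\Big).$$
Letting $n\to\infty$ we get $c\leq C(\e+\e^{-1}I^{-1/2})$, which is absurd for small $\e$ and large $I$. This proves (\ref{c4}).

We now freeze the heterogeneity $K$ scales above the block. By (\ref{g1}) and (\ref{c2}),
\begin{equation}\label{c5}
\frac1\ell\sum_{a\in\Z}\E|W(M_a;\Delta_a)-W(M_{a-K};\Delta_a)|\leq\frac C\ell\sum_{s=0}^{\ell-1}\omega_n(s,s+K).
\end{equation}
Thanks to (\ref{c4}), the limit of the right-hand side is small for large $\ell$, \emph{uniformly in $K$}.
\\
\textit{Step 3. }Set $w_a:=u(t_{a+\ell},\cdot)-u(t_a,\cdot)$. Then
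$$\Delta_a=w_a(X_{a+\ell})+e_a,\qquad e_a:=u(t_a,X_{a+\ell})-u(t_a,X_a).$$
The difference $X_{a+\ell}-X_a$ is a Gaussian step of variance at most $t_a$, independent of $X_a$. Parseval's identity gives
$$\sum_a\E|e_a|^2\leq\sum_\xi|\hat v(\xi)|^2\sum_a4\pi^2t_a|\xi|^2e^{-4\pi^2t_a|\xi|^2}\leq C\langle|v|^2\rangle.$$
The linear map $v\mapsto(e_a)_a$ is also bounded for the $L^\infty$ norms. By interpolation, $\sum_a\E\Psi(e_a)\leq C$, independently of $\ell$. Thus (\ref{g2}) and (\ref{c2}) imply
\begin{equation}\label{c6}
\frac1\ell\sum_{a\in\Z}\E|W(M_{a-K};\Delta_a)-W(M_{a-K};w_a(X_{a+\ell}))|\leq C\e+\frac{C_\e}\ell.
\end{equation}
\textit{Step 4. }By the heat equation, $w_a(2^{-a}x)=\dv\psi_a(x)$, where
$$\psi_a(x):=-2^{a-1}\int_{t_{a+\ell}}^{t_a}(Du)(t,2^{-a}x)\,dt.$$
Each $(D^i\psi_a)(2^a\,\cdot)$ is the convolution of $v$ with the dilate, at scale $2^{-a}$, of a Schwartz kernel with zero integral that depends only on $i$ and $\ell$. Parseval's identity and interpolation, as in Step 3, give
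$$\sum_a\langle\Psi([\psi_a])\rangle\leq C_\ell,\qquad\sum_a\langle|\A\,\dv\psi_a|^2\rangle\leq C_\ell\|\mathfrak a(D)v\|_{L^2}^2.$$
The point $X_{a-K}$ is uniform, and $X_{a+\ell}-X_{a-K}$ is an independent Gaussian step. After a dilation by $2^a$, the quantity $\E\,W(M_{a-K};w_a(X_{a+\ell}))$ is therefore the left-hand side in Lemma \ref{double}, with
$$\psi=\psi_a,\qquad\zeta(x)=u(t_{a-K},2^{-a}x),\qquad t=4^K-4^{-\ell}.$$
Given $\delta>0$, choose $K$ such that $4^K-1\geq t_\delta$. Then
\begin{equation}\label{c7}
\frac1\ell\sum_{a\in\Z}\E\,W(M_{a-K};w_a(X_{a+\ell}))\geq-\delta C_\ell-C_\delta C_\ell\|\mathfrak a(D)v\|^2_{L^2}.
\end{equation}
We gather (\ref{c3}), (\ref{c5}), (\ref{c6}) and (\ref{c7}), and let $n\to\infty$:
$$\liminf_{n\to\infty}\langle g(v_n)\rangle-g(0)\geq-\frac C\ell\sum_{s=0}^{\ell-1}\omega^*(s)-C\e-\frac{C_\e}\ell-\delta C_\ell.$$
It remains to let $\delta\to0$, then $\ell\to\infty$ using (\ref{c4}), and finally $\e\to0$.\hfill$\Box$
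\\
\\
\textit{Proof of Theorem \ref{main}. }Lemmata \ref{equi} and \ref{core} show that, for any $\nu$ as in Lemma \ref{equi} and any $\A$-quasiconvex $g$ with $p$-growth,
\begin{equation}\label{jensen}
\int g(z+y)\,d\nu(y)\geq g(z)\quad\text{for all }z\in\R^d.
\end{equation}

Assume that $f(x;\cdot)$ is $\A$-quasiconvex for a.e. $x$. Extract a subsequence of $\{v_n\}$ that realizes the lower limit in (\ref{lsc}) and generates a Young measure $\{\nu_x\}$. As $f\geq0$, that lower limit is at least $\int_\Omega\int f(x;y)\,d\nu_x(y)\,dx$ (see \cite{FM}, Section 2). The space of probability measures with finite $p$-th moment is separable for $d_p$. So a.e. $x_0\in\Omega$ is a Lebesgue point, in the $L^p$ sense, both of $v$ and of $x\mapsto\nu_x$.

For such an $x_0$, small $r>0$, and $\chi\in C_c^\infty(Q;[0,1])$, extend
$$y_n(x):=\chi(x)(v_n-v)(x_0+rx)$$
periodically from $Q$. Then $y_n\rightharpoonup0$ in $L^p$. Also $\A y_n\to0$ in $W^{-k,p}(\T^N)$, because the terms involving derivatives of $\chi$ are of lower order, hence compact. The distribution of $y_n$ converges to the average over $x\in Q$ of the images of $\nu_{x_0+rx}$ under $y\mapsto\chi(x)(y-v(x_0+rx))$. This measure satisfies (\ref{jensen}). As $r\to0$ and then $\chi\to1$, it converges for $d_p$ to the image of $\nu_{x_0}$ under $y\mapsto y-v(x_0)$. Taking $g=f(x_0;\cdot)$ and $z=v(x_0)$, we find $\int f(x_0;y)\,d\nu_{x_0}(y)\geq f(x_0;v(x_0))$. Integration in $x_0$ yields (\ref{lsc}).

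The converse is classical. Take $z$ and $\varphi$ as in (\ref{qc}), and $\chi\in C_c^\infty(\Omega;[0,1])$. Applying (\ref{lsc}) to $z+\chi(x)\varphi(nx)$, we get
$$\int_\Omega f(x;z)\,dx\leq\int_\Omega\int_Qf(x;z+\chi(x)\varphi(y))\,dy\,dx.$$
Let $\chi$ tend to the indicator of a ball. Lebesgue's differentiation theorem then gives (\ref{qc}) for $f(x;\cdot)$ at a.e. $x$. The exceptional set can be chosen independently of $(z,\varphi)$, since these pairs form a separable set for the uniform norm.\hfill$\Box$

\begin{rem}
For $m=0$, Theorem \ref{main} is the constant rank theorem of \cite{FM}. For $\A v=(\partial_iv_j)_{i\neq j}$, hypothesis (H) holds with $\Pi=0$ and $\xi_j=e_j$. The periodic solutions are the fields $(v_j(x_j))_j$, so $\A$-quasiconvexity is separate convexity by Fubini's theorem. We thus recover the lower semicontinuity theorems of \cite{Mu} and \cite{LMM}.
\end{rem}

\section{The planar case and the role of rational directions}

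We now take $N=2$, and we show that the rationality of the directions is the only issue. A line $\R\xi$ is called \emph{exceptional} if the rank of $A(\xi)$ is not maximal, and \emph{rational} if it contains a nonzero point of $\Z^2$.

\begin{prop}\label{plane}
Any operator $\A$ in two variables has finitely many exceptional lines. If they are all rational, then (H) holds.
\end{prop}
\textit{Proof. }Let $r$ be the maximal rank and $B(\xi):=A(\xi)^TA(\xi)$. Write $\det(\lambda I-B(\xi))=\lambda^{d-r}\chi_\xi(\lambda)$. The exceptional lines are the zeros of the nonzero homogeneous polynomial $\xi\mapsto\chi_\xi(0)$, so there are finitely many of them. Off these lines, the projection onto $\ker A(\xi)$ is $\chi_\xi(B(\xi))/\chi_\xi(0)$. For $\xi=(\cos t,\sin t)$, this is a meromorphic function of $t$ which is bounded on the real axis. It therefore has no real pole, and it extends smoothly across the exceptional lines.\hfill$\Box$

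\begin{theo}\label{dich}
Let $\mathcal D$ be a finite set of lines through the origin of $\R^2$, and consider the operators whose exceptional lines belong to $\mathcal D$.\\
i) The conclusion of Theorem \ref{main} holds for all these operators if and only if every line of $\mathcal D$ is rational.\\
ii) Assume that all cross-ratios of lines of $\mathcal D$ are rational, which is the case if $\mathcal D$ has at most three elements. Then there is a lattice such that the conclusion of Theorem \ref{main} holds for all these operators, once $\Z^2$ is replaced by that lattice in (\ref{qc}).\\
iii) Assume that some cross-ratio is irrational. Then there exist a first order operator $\A$ of this class and a continuous $f$, with $0\leq f\leq C(1+|\cdot|^4)$, which satisfies Jensen's inequality for the periodic $\A$-free fields of \emph{every} lattice, and for which (\ref{lsc}) fails along a uniformly bounded sequence of exact solutions.
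\end{theo}
\textit{Proof. }Item i). Sufficiency follows from Theorem \ref{main} and Proposition \ref{plane}. If $\R\xi\in\mathcal D$ is irrational, let $\A$ be the derivative of a scalar function in the direction orthogonal to $\xi$. Its $\Z^2$-periodic solutions are constant, so $f(z):=\max\{0,1-|z|\}$ is $\A$-quasiconvex. But (\ref{lsc}) fails for $v_n(x):=\sin(n\xi\cdot x)$.\\
Item ii). A linear change of variables sends up to three prescribed lines to lines spanned by $(1,0)$, $(0,1)$, $(1,1)$. The other lines then become rational, and item i) applies.\\
Item iii). After a linear change of variables, $\mathcal D$ contains the lines spanned by $(1,0)$, $(0,1)$, $(1,1)$ and $(1,\lambda)$, with $\lambda$ irrational. For $v=(a,b,b',c,c')$ with values in $\mathbb C^5\simeq\R^{10}$, set
$$\A v:=\big(\partial_2a,\ \partial_1b,\ \partial_1b',\ (\partial_1-\partial_2)c,\ (\lambda\partial_1-\partial_2)c'\big).$$
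If $v$ is $\A$-free and periodic for some lattice, the frequencies of $a$, of $(b,b')$, of $c$ and of $c'$ lie on the four lines respectively. No lattice contains nonzero points of all four lines, for $\lambda$ would then be rational. Hence
\begin{equation}\label{const}
\text{at least one of the five components of $v$ is constant.}
\end{equation}

Define
$$P_0(a,b,c):=|c-ab|^2+|a-c\overline b|^2+|b-c\overline a|^2,\qquad P(v):=P_0(a,b,c)+P_0(a,b',c').$$
Each product in $P$ involves two components whose frequencies lie on different lines, so its mean is the product of the means. By convexity, $\langle P(v)\rangle\geq P(\langle v\rangle)$ for all periodic $\A$-free $v$.

If $P_0(a,b,c)=0$, each of $|a|,|b|,|c|$ is the product of the other two, so they all equal $0$ or all equal $1$. If $P_0\leq1$ and the moduli are $r_1\geq r_2\geq r_3$, then $r_1r_2\leq r_2+1$ and $r_1\leq r_2^2+1$, which forces $r_1<3$. By compactness, there exists $\e>0$ such that $\{P\leq\e\}\subset U_0\cup U_1$, where $U_0$ (resp. $U_1$) is the set on which all five moduli are smaller (resp. larger) than $1/2$. Set
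$$f:=P\ \text{ on }U_1,\qquad f:=\max\{P,\e\}\ \text{ outside }U_1.$$
This function is continuous, because $P>\e$ on $\partial U_1$, and $f\geq P$.

Let $v$ be periodic and $\A$-free, with mean $z$. If $f(z)=P(z)$, then $\langle f(v)\rangle\geq\langle P(v)\rangle\geq f(z)$. Otherwise $z\in U_0$ and $f(z)=\e$. By (\ref{const}), $v$ then never enters $U_1$, so $f(v)\geq\e$ everywhere. Jensen's inequality holds in both cases.

On the other hand, the field
$$v(x):=\big(e^{ix_1},\ e^{ix_2},\ e^{i\lambda x_2},\ e^{i(x_1+x_2)},\ e^{i(x_1+\lambda x_2)}\big)$$
is $\A$-free and $f(v)=0$ everywhere. The sequence $v(n\,\cdot)$ converges weakly-* to $0$, while $f(0)=\e>0$.\hfill$\Box$

\begin{rem}
Theorem \ref{dich} covers Tartar's three-direction operator, and all systems $(\partial_t+c_j\partial_x)v_j=0$ with rational speeds $c_j$. It also covers the curl restricted to a subspace $\mathcal L$ of $\R^{d\times2}$, when the lines on which $\dim\{a:a\otimes\xi\in\mathcal L\}$ is not minimal are rational. Lower semicontinuity along gradients that approach $\mathcal L$ in $L^p$, for an integrand with $p$-growth defined on $\mathcal L$ and evaluated at their projections, can then be tested on the periodic gradients that lie exactly in $\mathcal L$.
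\end{rem}

\begin{rem}
For $N\geq3$ the rank may drop on more than finitely many lines, and Theorem \ref{main} does not cover that situation. Even for a finite union of rational subspaces, our method would require an analogue of Proposition \ref{dense} for functions of several linear forms, which we have not proved.
\end{rem}

\begin{thebibliography}{50}

\bibitem{AF} E. Acerbi, N. Fusco : \textit{Semicontinuity problems in the calculus of variations}, Arch. Rat. Mech. Anal., \textbf{86}, 1984, 125-145.

\bibitem{AGH} L. Auslander, L. Green, F. Hahn : Flows on homogeneous spaces, Annals of Mathematics Studies 53, Princeton University Press, 1963.

\bibitem{BF} J.-F. Babadjian, G.A. Francfort : \textit{Spatial heterogeneity in 3D-2D dimensional reduction}, ESAIM Control Optim. Calc. Var., \textbf{11}, 2005, 139-160.

\bibitem{BoFo} M. Bocea, I. Fonseca : \textit{Equi-integrability results for 3D-2D dimension reduction problems}, ESAIM Control Optim. Calc. Var., \textbf{7}, 2002, 443-470.

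\bibitem{CS} P. Candela, O. Sisask : \textit{Convergence results for systems of linear forms on cyclic groups and periodic nilsequences}, SIAM J. Discrete Math., \textbf{28}, 2014, 786-810.

\bibitem{CG} L. Corwin, F.P. Greenleaf : Representations of nilpotent Lie groups and their applications, Part I, Cambridge University Press, 1990.

\bibitem{CR} E. Curc\u{a}, B. Rai\c{t}\u{a} : \textit{Comparison of polynomial matrix differential operators}, Preprint arXiv:2603.03747, 2026.

\bibitem{Da} B. Dacorogna : Weak continuity and weak lower semicontinuity of non-linear functionals, Lecture Notes in Mathematics 922, Springer-Verlag, Berlin, 1982.

\bibitem{dL} K. de Leeuw : \textit{On $L_p$ multipliers}, Ann. of Math., \textbf{81}, 1965, 364-379.

\bibitem{FM} I. Fonseca, S. M\"uller : \textit{$\A$-quasiconvexity, lower semicontinuity, and Young measures}, SIAM J. Math. Anal., \textbf{30}, 1999, 1355-1390.

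\bibitem{GR2} A. Guerra, B. Rai\c{t}\u{a} : \textit{On the necessity of the constant rank condition for $L^p$ estimates}, C. R. Math. Acad. Sci. Paris, \textbf{358}, 2020, 1091-1095.

\bibitem{GR1} A. Guerra, B. Rai\c{t}\u{a} : \textit{Quasiconvexity, null Lagrangians, and Hardy space integrability under constant rank constraints}, Arch. Rat. Mech. Anal., \textbf{245}, 2022, 279-320.

\bibitem{HKL} T.L.J. Harris, B. Kirchheim, C.-C. Lin : \textit{Two-by-two upper triangular matrices and Morrey's conjecture}, Calc. Var. Partial Differential Equations, \textbf{57}, 2018, Paper 73.

\bibitem{HK} B. Host, B. Kra : \textit{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math., \textbf{161}, 2005, 397-488.

\bibitem{Kr} J. Kristensen : \textit{Lower semicontinuity in spaces of weakly differentiable functions}, Math. Ann., \textbf{313}, 1999, 653-710.

\bibitem{LMM} J. Lee, P.F.X. M\"uller, S. M\"uller : \textit{Compensated compactness, separately convex functions and interpolatory estimates between Riesz transforms and Haar projections}, Comm. Partial Differential Equations, \textbf{36}, 2011, 547-601.

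\bibitem{Le} A. Leibman : \textit{Pointwise convergence of ergodic averages for polynomial sequences of translations on a nilmanifold}, Ergodic Theory Dynam. Systems, \textbf{25}, 2005, 201-213.

\bibitem{Mo} C.B. Morrey : \textit{Quasi-convexity and the lower semicontinuity of multiple integrals}, Pacific J. Math., \textbf{2}, 1952, 25-53.

\bibitem{Mu} S. M\"uller : \textit{Rank-one convexity implies quasiconvexity on diagonal matrices}, Internat. Math. Res. Notices, \textbf{20}, 1999, 1087-1095.

\bibitem{Mur} F. Murat : \textit{Compacit\'e par compensation : condition n\'ecessaire et suffisante de continuit\'e faible sous une hypoth\`ese de rang constant}, Ann. Scuola Norm. Sup. Pisa Cl. Sci., \textbf{8}, 1981, 69-102.

\bibitem{Ra} B. Rai\c{t}\u{a} : \textit{Potentials for $\A$-quasiconvexity}, Calc. Var. Partial Differential Equations, \textbf{58}, 2019, Paper 105.

\bibitem{Ro} H.P. Rosenthal : \textit{On the subspaces of $L^p$ ($p>2$) spanned by sequences of independent random variables}, Israel J. Math., \textbf{8}, 1970, 273-303.

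\bibitem{Sv} V. \v{S}ver\'ak : \textit{Rank-one convexity does not imply quasiconvexity}, Proc. Roy. Soc. Edinburgh Sect. A, \textbf{120}, 1992, 185-189.

\bibitem{Ta1} L. Tartar : \textit{Compensated compactness and applications to partial differential equations}, in Nonlinear analysis and mechanics: Heriot-Watt Symposium IV, Pitman, 1979, 136-212.

\bibitem{Ta2} L. Tartar : \textit{Some remarks on separately convex functions}, in Microstructure and phase transition, IMA Vol. Math. Appl. 54, Springer-Verlag, 1993, 191-204.

\end{thebibliography}
\end{document}
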